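\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\pfr}{\mathfrak{p}}
\newcommand{\ACFA}{\mathsf{ACFA}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A natural difference closed field\\ and the analytic existence theorem for difference equations}
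\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pc$ be the field of complex-valued functions on the real line that have a convergent Puiseux expansion at every point. We show that the shift $f(z)\mapsto f(z+1)$ makes $\Pc$ a difference closed field, that is, a model of $\ACFA$. No ultrafilter or other choice enters the definition.

The proof gives a general analytic existence theorem for ordinary difference algebra. Every irreducible difference variety over $\Cb(z)$ has a generic point that is analytic on a real half-line, and one that is holomorphic along a whole horizontal line. Cohn's theorem of 1966 gave piecewise analytic generic points. A finitely generated difference field of characteristic $0$ embeds in the ring of analytic functions $\Rb\to\Cb$ if and only if its algebraic numbers are fixed.

We deduce that analytic solvability of difference equations over $\Qb$ is decidable, exhibit an explicit pseudofinite field, and show that lines cannot be replaced by strips.
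\end{abstract}

\maketitle

\section*{Introduction}

Difference algebra has long lacked a way back from its abstract solutions to analytic functions. For differential equations there is one: by Seidenberg's embedding theorem \cite{Seidenberg}, every finitely generated differential field of characteristic $0$ is a field of meromorphic functions. The theory of difference equations also began with functions, in the work of Ritt and Doob \cite{RittDoob}. But its Nullstellensatz \cite{RittRaudenbush} and its basic existence theorem \cite{Cohn48} provide solutions only in abstract fields with an endomorphism $\sigma$. The problem is whether these can be realized by analytic functions, with $\sigma f(z)=f(z+1)$.

The closest general result is due to Cohn \cite{Cohn66}. He realized generic points of difference varieties over $\Cb(z)$ by what he called permitted functions. These are piecewise analytic on the non-negative real axis, and the pieces need not join. More recent general theorems give solutions in sequences \cite{PSW}, or in meromorphic germs along the discrete set $\Zb$ \cite{LOPS}. Solutions on connected domains are known for special classes, such as linear equations \cite{Praagman} and equations $f(z+1)=R(f(z))$ with $R$ rational \cite{Shimomura,Yanagihara}.

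There is a matching gap in model theory. A difference field is \emph{difference closed} if every finite system of difference equations and inequations over it that is solvable in an extension field is solvable in the field itself. These fields are the models of the theory $\ACFA$ \cite{Macintyre,CH}. The known examples come from abstract chains of extensions, from Baire-generic automorphisms, or from ultraproducts of Frobenius maps, by a deep theorem of Hrushovski \cite{Hrushovski}. We know of no earlier example that is given outright as a field of functions.

We solve both problems with an idea of Hanson \cite{Hanson}. He observed that Seidenberg's local embedding lemma makes the stalk of meromorphic functions differentially closed, provided the stalk is taken at a point that avoids every singularity. No such point exists, so he supplied one by Baire category and a maximal ideal.

For the shift, the place where we take germs must be invariant, and it must be connected if we want a field. This suggests a horizontal line. But every line passes through the branch point of some $\sqrt{z-a}$, and so we ask:

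\begin{center}
Are the germs along a horizontal line that misses every singularity a difference closed field?
\end{center}

The only singularities that algebraic difference equations force on us turn out to be algebraic. We can therefore name such a line explicitly: it is $\Rb+i0$, running infinitesimally above the real axis. The germs along it with algebraic singularities on $\Rb$ form the field $\Pc$ of Definition~\ref{defn:P}. Our main results are the following.
\begin{itemize}
\item $\Pc$ is difference closed (Theorem~\ref{thm:closed}).
\item Seidenberg's theorem holds for finitely generated difference fields and functions analytic on a line, under a necessary condition on algebraic numbers (Theorem~\ref{thm:Seidenberg}).
\item Every irreducible difference variety over $\Cb(z)$ has an analytic generic point (Theorem~\ref{thm:generic}).
\end{itemize}

Most of the work goes into a substitute for Seidenberg's lemma. That lemma rests on Cauchy's local existence theorem, whereas a solution of a difference equation has to travel from $z$ to $z+1$ and then agree exactly with a prescribed algebraic function of itself. We use the connectedness of irreducible complex varieties to arrive on the correct branch, and a gluing argument to make the agreement exact. Baire's theorem rules out unwanted relations and singularities.

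Section~\ref{sec:field} defines $\Pc$, and Section~\ref{sec:closed} proves that it is difference closed. Section~\ref{sec:analytic} contains the existence theorems and their consequences, with one refinement deferred to Appendix~\ref{ap:half-line}. Section~\ref{sec:questions} gives counterexamples to stronger statements and some questions.

\section{The field $\Pc$}
\label{sec:field}

Fields have characteristic $0$ unless stated otherwise. A difference field is \emph{inversive} if $\sigma$ is bijective. If $a$ is a finite tuple in an inversive extension of $K$, we write $K\langle a\rangle=K(\sigma^ia:i\in\Zb)$. Every difference field has an inversive closure \cite[Sec.~2.1]{Levin}, so every finitely generated extension of an inversive $K$ is contained in some $K\langle a\rangle$.

For an open interval $J\subseteq\Rb$, let $\Oc(J)$ be the ring of analytic functions $J\to\Cb$. For $t\in\Rb$ and $\im z\ge0$, we compute $(z-t)^{1/n}$ using $0\le\arg(z-t)\le\pi$.

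\begin{defn}\label{defn:P}
A \emph{Puiseux function} on $J$ is an analytic function $f:J\setminus S\to\Cb$, with $S$ closed and discrete in $J$, such that for every $t\in S$ there are $n\geq1$ and a germ $g$ meromorphic at $0$ with
\[
f(z)=g\bigl((z-t)^{1/n}\bigr)\qquad\text{for all real $z\ne t$ near $t$.}
\]
We identify functions that agree off a closed discrete set, and write $\Pc(J)$ for the resulting ring. We put $\Pc=\Pc(\Rb)$ and $\sigma f(z)=f(z+1)$.
\end{defn}

A Puiseux function is a continuous map to the Riemann sphere. Its local expansions extend it holomorphically to upper half-discs centered on $J$, and these extensions agree on overlaps. So it is holomorphic on some \emph{collar} $\{t+iy:t\in J,\ 0<y<\eta(t)\}$, with $\eta$ continuous and positive.

\begin{prop}\label{prop:ACF}
$\Pc(J)$ is an algebraically closed field. In particular, restriction to a non-empty open subinterval is injective.
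\end{prop}
\begin{proof}
The set of points at which $f$ has zero expansion is open and closed in $J$. So a non-zero $f$ has a non-zero expansion everywhere, and $1/f$ is a Puiseux function.

Let $H\in\Pc(J)[Y]$ be monic and irreducible. On some collar its coefficients are holomorphic and its discriminant has no zero. Collars are simply connected, so $H$ has a holomorphic root $\vartheta$ there. By the Newton--Puiseux theorem, $H$ splits over the convergent Puiseux series at each $t\in J$, and on a small half-disc $\vartheta$ is one of the resulting roots. Thus the boundary values of $\vartheta$ form a root in $\Pc(J)$.
\end{proof}

\begin{defn}
Let $E$ be a subfield of $\Pc(J)$. A point $t\in J$ is \emph{$E$-regular} if every element of $E$ is analytic at $t$. In that case evaluation at $t$ is a field embedding $E\to\Cb$.
\end{defn}

If $E$ is countable, then all but countably many points are $E$-regular. If $E$ is an inversive difference subfield of $\Pc$, then its set of regular points is invariant under $\Zb$.

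\begin{lem}\label{lem:regular}
If $E\subseteq E'\subseteq\Pc(J)$ and $E'/E$ is algebraic, then every $E$-regular point is $E'$-regular.
\end{lem}
\begin{proof}
The discriminant of a minimal polynomial over $E$ is a non-zero element of $E$, so it does not vanish at an $E$-regular point. All roots are then analytic there by the implicit function theorem.
\end{proof}

\section{$\Pc$ is difference closed}
\label{sec:closed}

We use the maximum norm on $\Cb^n$. If $H$ is a polynomial with coefficients in $\Pc$, then $H_z$ is the complex polynomial obtained by evaluating its coefficients at $z$.

\subsection{Generic choices}

A real curve should generically miss a complex hypersurface. The next two lemmas give the form of this principle that we need.

\begin{lem}\label{lem:avoid}
Let $I\subseteq\Rb$ be an interval, let $B\subseteq\Cb^n$ be open and connected, and let $G$ be holomorphic near $I\times B$. Suppose that $G(t,\cdot)\not\equiv0$ for each $t\in I$. Then for almost every $s\in B$, the function $G(\cdot,s)$ has no zero on $I$.
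\end{lem}
\begin{proof}
At each zero of $G$ in $I\times B$ there are a multi-index $\alpha$ and an index $j$ with $\partial_s^\alpha G=0$ and $\partial_{s_j}\partial_s^\alpha G\ne0$. For fixed $\alpha$ and $j$, these conditions define a real submanifold of $\Rb\times\Cb^n$ of dimension $2n-1$. Its projection to $\Cb^n$ has measure zero.
\end{proof}

\begin{lem}\label{lem:Baire}
Let $E\subseteq\Pc(J)$ be a countable field, and let $\Xc$ be an open subset of a complex Fr\'echet space. For $p\in\Xc$, let $g^p=(g^p_\lambda)_\lambda$ be a family in $\Oc(J)$, indexed by a fixed countable set. Assume that
\begin{enumerate}
\item each $g^p_\lambda(t)$ is continuous in $(t,p)$, and extends holomorphically in $(t,p)$ when $p$ is confined to a finite-dimensional affine subspace, and
\item for each $t\in J$ and all distinct $\lambda_1,\dots,\lambda_n$, the map $p\mapsto(g^p_{\lambda_1}(t),\dots,g^p_{\lambda_n}(t))$ is open.
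\end{enumerate}
Then for a comeager set of $p$, the family $g^p$ is algebraically independent over $E$ and every $E$-regular point is $E(g^p)$-regular.
\end{lem}
\begin{proof}
Let $H$ be a non-zero polynomial over $E$. Let $I\subseteq J$ be a compact interval with rational endpoints on which the non-zero coefficients of $H$ are analytic and have no zero. The set $\Xc_{H,I}$ of $p$ for which $H(g^p)$ has no zero on $I$ is open.

To see that it is dense, let $\mathcal U\subseteq\Xc$ be non-empty, open and convex. By (2), for each $t\in I$ some $p\in\mathcal U$ has $H(g^p)(t)\ne0$. By compactness, finitely many $p$ serve for all $t\in I$. Apply Lemma~\ref{lem:avoid} to the intersection of $\mathcal U$ with their complex affine span.

Now let $p$ lie in all of the countably many sets $\Xc_{H,I}$, and let $t$ be $E$-regular. For each $H\neq0$, some such $I$ contains $t$, so $H(g^p)(t)\ne0$. Both conclusions follow.
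\end{proof}

\subsection{Arriving on the correct branch}

\begin{lem}\label{lem:branch}
Let $K\subseteq\Pc$ be an algebraically closed subfield for which $0$ and $1$ are regular. Let $H\in K[w,Y]$ be irreducible and monic in $Y$, where $w=(w_1,\dots,w_n)$, and let $\Delta\in K[w]$ be its discriminant. For $j=0,1$, fix a point
\[
(q_j,\theta_j)\in V_j:=\{(w,Y)\in\Cb^{n+1}:H_j(w,Y)=0,\ \Delta_j(w)\ne0\}.
\]
Then there is a continuous path $q:[0,1]\to\Cb^n$ from $q_0$ to $q_1$ with the following property. For every $\eps>0$ there is $\delta>0$ such that, whenever $J\supseteq[0,1]$ and $g\in\Oc(J)^n$ satisfies $|g-q|<\delta$ on $[0,1]$, the polynomial $H(g,Y)$ has a root $\vartheta\in\Pc(J)$ that is analytic at $j$ with $|\vartheta(j)-\theta_j|<\eps$, for both $j=0$ and $j=1$.
\end{lem}
\begin{proof}
Since $K$ is algebraically closed and evaluation at $j$ is an embedding, $H_j$ is irreducible over $\Cb$. So $V_j$ is a smooth irreducible variety, and is path connected.

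We first find a place where the path can wait while $z$ passes the singularities of the coefficients. For $t\in[0,1]$, let $m_t\in\Qb$ be the least order at $t$ of a coefficient of $\Delta$. Put $\Delta^\flat_t=\lim_{z\to t}(z-t)^{-m_t}\Delta_z$, a non-zero complex polynomial. For $t=0,1$, and for all but finitely many other $t$, the coefficients are analytic at $t$ and $\Delta_t^\flat=\Delta_t$. Lemma~\ref{lem:avoid}, applied between the exceptional points, gives $w_*\in\Cb^n$ with $\Delta^\flat_t(w_*)\ne0$ for all $t\in[0,1]$.

For $0<\eta<1/2$, consider the simply connected domain
\[
\Omega=\{0<\re z<1,\ 0<\im z<\eta\}\cup\{|z|<\eta\}\cup\{|z-1|<\eta\}.
\]
By compactness of $[0,1]$, we can choose $\eta$ so that the coefficients of $H$ are holomorphic on $\Omega$, and $\Delta_z(w)\ne0$ for $z\in\Omega$ and $|w-w_*|<\eta$. Fix a holomorphic root $\Theta_*(z,w)$ of $H_z(w,Y)$ on this set.

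Choose a path $(\alpha_j,\beta_j):[0,1]\to V_j$ from $(q_j,\theta_j)$ to $(w_*,\Theta_*(j,w_*))$. Choose $0<\kappa<\eta/2$ such that
\[
\Delta_z(\alpha_j(s)+v)\ne0\qquad\text{for }s\in[0,1],\quad|z-j|<2\kappa,\quad|v|<2\kappa.
\]
This set of triples $(s,z,v)$ is convex. So $H_z(\alpha_j(s)+v,Y)$ has a continuous root $\Theta_j(s,z,v)$ on it with $\Theta_j(0,j,0)=\theta_j$. Uniqueness of lifts gives $\Theta_j(s,j,0)=\beta_j(s)$, and then $\Theta_j(1,z,v)=\Theta_*(z,w_*+v)$. Define
\[
q(t)=\begin{cases}\alpha_0(t/\kappa)&0\le t\le\kappa,\\ w_*&\kappa\le t\le1-\kappa,\\ \alpha_1((1-t)/\kappa)&1-\kappa\le t\le1.\end{cases}
\]

Suppose that $|g-q|<\delta\le\kappa$ on $[0,1]$. For $z=t+iy$, put $v(z)=g(z)-q(t)$. If $y_0>0$ is small, then $|v(z)|<2\kappa$ on the rectangle $0\le t\le1$, $0<y<y_0$. On the three ranges of $t$ above, the formulas
\[
\Theta_0(t/\kappa,z,v(z)),\qquad\Theta_*(z,g(z)),\qquad\Theta_1((1-t)/\kappa,z,v(z))
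\]
fit together into a continuous root of $H_z(g(z),Y)$ on this rectangle, where the discriminant has no zero.

By Proposition~\ref{prop:ACF}, $H(g,Y)$ splits in $\Pc(J)$. After decreasing $y_0$, its roots are holomorphic on the rectangle and take distinct values at each point. Our continuous root is therefore one of them, say $\vartheta$. It is analytic at $j$ because $\Delta_j(g(j))\ne0$. Its value there is $\Theta_j(0,j,g(j)-q_j)$, which tends to $\theta_j$ as $\delta\to0$.
\end{proof}

\subsection{Making the ends match}

For $0<h<1/4$, put
\[
D_h=(-h,h)+i(-h,h),\qquad Q_h=(-h,1+h)+i(-h,h).
\]
The next proof combines a bounded solution of $\bar\partial$ with a contraction. This is the standard method behind Cartan-type gluing lemmas; compare \cite[Ch.~5]{Forstneric}.

\begin{lem}\label{lem:glue}
Let $\Phi(z,x)$ be a $\Cb^r$-valued holomorphic map near $(0,x_0)\in\Cb\times\Cb^r$, with $\partial_x\Phi(0,x_0)$ invertible. Let $\gamma:[0,1]\to\Cb^r$ be a continuous path from $x_0$ to $\Phi(0,x_0)$, and let $\eps>0$. Then there are $h\in(0,1/4)$, an open ball $B\subseteq\Cb^r$ about $0$, and a holomorphic map $f:Q_h\times B\to\Cb^r$ such that
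\begin{enumerate}
\item $f(z+1,s)=\Phi(z,f(z,s))$ for $z\in D_h$ and $s\in B$,
\item $|f(t,s)-\gamma(t)|<\eps$ for $t\in[0,1]$ and $s\in B$, and
\item $f(z,\cdot)$ is an open map for every $z\in Q_h$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $H^\infty$ for bounded holomorphic functions with the supremum norm. We first construct linear maps $T_h:H^\infty(D_h)\to H^\infty(Q_h)$, of norm at most a constant $C$ independent of $h$, such that
\[
(T_hg)(z+1)-(T_hg)(z)=g(z)\qquad(z\in D_h).
\]
Take a smooth $\chi:\Rb\to[0,1]$ that is $0$ below $-h/2$ and $1$ above $h/2$, with $|\chi'|\le2/h$. Define a smooth function $v_0$ on $Q_h$ to be $(\chi(\re z)-1)g(z)$ on $D_h$, to be $\chi(\re z-1)g(z-1)$ on $D_h+1$, and to be $0$ elsewhere. Then $v_0(z+1)-v_0(z)=g(z)$ on $D_h$. Put
\[
\mu(\zeta)=\tfrac12\chi'(\re\zeta)g(\zeta),\qquad v_1(z)=\int_{D_h}\cot(\pi(z-\zeta))\,\mu(\zeta)\,dA(\zeta).
\]
The function $v_1$ is continuous and $1$-periodic. Since $1/(\pi z)$ is a fundamental solution of $\partial/\partial\bar z$, we have $\bar\partial v_1=\bar\partial v_0$ on $Q_h$. For $z\in Q_h$, the kernel is bounded by a constant times $|z-\zeta|^{-1}+|z-1-\zeta|^{-1}$, whose integral over $D_h$ is $O(h)$. As $|\mu|\le\|g\|/h$, the map $T_hg=v_0-v_1$ is as required.

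Choose a polynomial map $c$ that agrees with $\gamma$ at $0$ and $1$ and is within $\eps/2$ of it on $[0,1]$. Choose a matrix $\Lambda$ with $e^\Lambda=\partial_x\Phi(0,x_0)$. The substitution $f=c+e^{z\Lambda}v$ turns (1) into
\[
v(z+1)-v(z)=R(z,v(z)),\qquad R(z,v)=e^{-(z+1)\Lambda}\bigl(\Phi(z,c(z)+e^{z\Lambda}v)-c(z+1)\bigr)-v.
\]
Here $R(0,0)=0$ and $\partial_vR(0,0)=0$. Choose $\kappa>0$ so that $R$ is holomorphic with $\|\partial_vR\|\le1/(4C)$ for $|z|,|v|\le\kappa$, and so that $\kappa\|e^{t\Lambda}\|<\eps/2$ on $[0,1]$. Then choose $h<\min(\kappa/2,1/4)$ so that $|R(z,0)|\le\kappa/(4C)$ on $D_h$.

Let $B=\{|s|<\kappa/2\}$. For $s\in B$, the map $v\mapsto s+T_hR(\cdot,v)$ preserves the closed ball of radius $\kappa$ in $H^\infty(Q_h)^r$ and has Lipschitz constant at most $1/4$. Its fixed point $v_s(z)$ is a uniform limit of iterates, so it is holomorphic in $(z,s)$. The corresponding $f$ satisfies (1) and (2). Finally $\|v_s-v_{s'}\|\le\frac43|s-s'|$, and so $|v_s(z)-v_{s'}(z)|\ge\frac23|s-s'|$ for every $z$. Thus $f(z,\cdot)$ is injective, and hence open.
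\end{proof}

\subsection{From one period to the whole line}

Put $J=(-h,1+h)$ and $I=(-h,h)$. For $j=0,1$, define the embedding $\rho_j:\Pc(J)\to\Pc(I)$ by $(\rho_jf)(z)=f(z+j)$.

\begin{lem}\label{lem:extend}
Let $F$ be an inversive difference field, let $L=F\langle b\rangle$, and put $E_n=F(b,\sigma b,\dots,\sigma^nb)$. Suppose that $L/E_0$ is algebraic and that $[E_{n+1}:E_n]$ is the same for all $n\ge0$. Let $\psi:E_1\to\Pc(J)$ be a field embedding such that
\begin{equation}\label{eq:match}
\rho_0\psi\sigma=\rho_1\psi
\end{equation}
on $E_0$. Then there is a difference field embedding $\varphi:L\to\Pc$ with $\varphi(c)|_J=\psi(c)$ for all $c\in E_1$.
\end{lem}
\begin{proof}
Suppose that $\psi$ is defined on $E_n$ and that \eqref{eq:match} holds on $E_{n-1}$. The field $E_{n+1}$ is the compositum of $E_n$ and $\sigma E_n$, and $[E_{n+1}:E_n]=[\sigma E_n:\sigma E_{n-1}]$. Hence
\[
E_{n+1}=E_n\otimes_{\sigma E_{n-1}}\sigma E_n.
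\]
The embeddings $\rho_0\psi$ of $E_n$ and $\rho_1\psi\sigma^{-1}$ of $\sigma E_n$ agree on $\sigma E_{n-1}$, so they combine into an embedding $E_{n+1}\to\Pc(I)$. Its image is algebraic over the algebraically closed field $\rho_0\Pc(J)$, and so lies in it. Composing with $\rho_0^{-1}$ extends $\psi$ to $E_{n+1}$, with \eqref{eq:match} on $E_n$. By induction we obtain $\psi$ and \eqref{eq:match} on $E_\infty=\bigcup_nE_n$.

Next, $\rho_0\psi\sigma$ is an embedding of $\sigma^{-1}E_\infty$ that extends $\rho_1\psi$. Since $\sigma^{-1}E_\infty/E_\infty$ is algebraic, its image lies in $\rho_1\Pc(J)$. Composing with $\rho_1^{-1}$ extends $\psi$ and \eqref{eq:match} to $\sigma^{-1}E_\infty$. Repeating this, we reach $L=\bigcup_n\sigma^{-n}E_\infty$.

For $c\in L$ and $n\in\Zb$, define $\varphi(c)(z)=\psi(\sigma^nc)(z-n)$ on $J+n$. These definitions agree on overlaps by \eqref{eq:match}, and $\varphi$ commutes with $\sigma$ by construction.
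\end{proof}

\subsection{The embedding lemma}

\begin{defn}
Let $K$ be inversive and $L=K\langle a\rangle$. \emph{Coordinates} for $L/K$ are finite tuples $u=(u_1,\dots,u_m)$ and $x=(x_1,\dots,x_r)$ in $L$ such that the elements $\sigma^iu_j$ $(i\in\Zb)$ and $x_l$ together form a transcendence basis of $L/K$.
\end{defn}

Coordinates always exist. Take a maximal subtuple $u$ of $a$ whose transforms are algebraically independent over $K$. The transforms of any other entry of $a$ satisfy an algebraic relation over $K\langle u\rangle$. Shifting a shortest such relation in both directions shows that $L/K\langle u\rangle$ has finite transcendence degree. Either tuple may be empty, in which case the corresponding choice below is vacuous.

\begin{prop}\label{prop:main}
Let $K\subseteq\Pc$ be a countable, algebraically closed, inversive difference subfield, and let $L=K\langle a\rangle$ be an abstract extension. There is a difference field embedding $\varphi:L\to\Pc$ over $K$ such that
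\begin{enumerate}
\item every $K$-regular point is $\varphi(L)$-regular.
\end{enumerate}
Given coordinates $(u,x)$, a $K$-regular point $t_0$, a countable field $k\subseteq\Cb$ and a countable set $Z\subseteq\Rb$, we can also arrange that
\begin{enumerate}
\setcounter{enumi}{1}
\item $\varphi(u)$ is entire, $\varphi(x)$ is analytic on $[t_0,t_0+1]$, and the numbers
\[
\varphi(u_j)(\zeta)\quad(j\le m,\ \zeta\in Z),\qquad\varphi(x_l)(\zeta)\quad(l\le r,\ \zeta\in Z\cap[t_0,t_0+1))
\]
are jointly algebraically independent over $k$.
\end{enumerate}
\end{prop}
\begin{proof}
Real translations are automorphisms of $(\Pc,\sigma)$, so we may assume that $t_0=0$.

\emph{Step 1: reduction to one polynomial.} Put $F=K\langle u\rangle$ and $b=(x,a)$, and define $E_n$ as in Lemma~\ref{lem:extend}. The degrees $[E_{n+1}:E_n]$ are finite. They are non-increasing, because $E_{n+1}$ is the compositum of $E_n$ and $\sigma E_n$. After replacing $b$ by $(b,\dots,\sigma^nb)$ for a large $n$, they are constant. (This is the usual construction of the limit degree \cite{Cohn65}.)

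Write $E_0=F(x,\beta)$ and $E_1=F(x,\theta)$. Let $M$ and $H$ be the minimal polynomials of $\beta$ and $\theta$ over $F(x)$, and let $M^\sigma$ be obtained by applying $\sigma$ to the coefficients of $M$. After rescaling $\theta$, the coefficients of $H$ are polynomials over $K$ in $x$ and the transforms of $u$. Put
\[
U=(\sigma^iu)_{|i|\le N},\qquad w=(U,x),\qquad E=K(w,\theta).
\]
We take $N$ so large that $H\in K[w,Y]$ and that $E$ contains $\sigma x$, $\beta$, $\sigma\beta$ and the coefficients of $M^\sigma$. Note that $H$ is irreducible in $K[w,Y]$.

Since $L$ is countable, evaluation at $0$ extends from $K$ to a field embedding $\xi_0:L\to\Cb$. Then $\xi_1=\xi_0\sigma$ extends evaluation at $1$. Apply Lemma~\ref{lem:branch} to the points $(q_j,\theta_j)=\xi_j(w,\theta)$, which lie in $V_j$ because $\xi_j$ is injective. We obtain a path $q=(q^U,q^x)$.

\emph{Step 2: the matching conditions.} Let $\Theta(z,w)$ be the holomorphic root of $H_z(w,Y)$ near $(0,q_0)$ with value $\theta_0$ there. Write $\sigma x=A(w,\theta)/A'(w)$, where $A$ is a tuple of polynomials over $K$ and $A'$ is a non-zero polynomial over $K$. Then
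\[
\Psi(z,w)=A_z(w,\Theta(z,w))/A'_z(w)
\]
is holomorphic near $(0,q_0)$, and $\Psi(0,q_0)=\xi_0(\sigma x)=q^x(1)$. Both $x$ and $\sigma x$ are transcendence bases of $E_1/F$, so the Jacobian determinant $\det(\partial(\sigma x)/\partial x)\in E_1$ is non-zero. By implicit differentiation, its image under $\xi_0$ is $\det\partial_x\Psi(0,q_0)$. Thus $\partial_x\Psi(0,q_0)$ is invertible.

For $J\supseteq[0,1]$, call a field embedding $\psi:E_1\to\Pc(J)$ over $K$ \emph{$\eps$-close} if $0$ and $1$ are regular for its image and $|\psi(w,\theta)(j)-(q_j,\theta_j)|<\eps$ for $j=0,1$. Each $c\in E$ is a rational expression in $(w,\theta)$ whose denominator is not killed by $\xi_j$. So $\psi(c)(j)$ tends to $\xi_j(c)$ as $\eps\to0$, uniformly over $\eps$-close $\psi$. We can therefore fix $\eps>0$ such that every $\eps$-close $\psi$ has the following properties.
\begin{enumerate}
\item[(a)] $\psi(\sigma x)(z)=\Psi(z,\psi(w)(z))$ for $z$ near $0$.
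\item[(b)] The numbers $\psi(\sigma\beta)(0)$ and $\psi(\beta)(1)$ lie in a disc that contains exactly one root of $\psi(M^\sigma)_0$, counted with multiplicity.
\end{enumerate}
For (a), uniqueness in the implicit function theorem gives $\psi(\theta)(z)=\Theta(z,\psi(w)(z))$ near $0$. For (b), both numbers tend to $\xi_0(\sigma\beta)=\xi_1(\beta)$, which is a simple root of $\xi_0(M^\sigma)$.

Let $\delta\le\eps$ be given by Lemma~\ref{lem:branch} for this $\eps$.

\emph{Step 3: choosing $u$.} Let $q^{(i)}$ be the part of $q^U$ that corresponds to $\sigma^iu$. For $-N\le i<N$ we have $q^{(i)}(1)=\xi_0(\sigma^{i+1}u)=q^{(i+1)}(0)$. So $u_*(t+i)=q^{(i)}(t)$ defines a continuous map $u_*:[-N,N+1]\to\Cb^m$.

For $0<\delta'\le\delta$, consider the entire maps $\hat u:\Cb\to\Cb^m$ with $|\hat u-u_*|<\delta'$ on $[-N,N+1]$. They form an open subset of a Fr\'echet space, which is non-empty by Weierstrass approximation. Put $\hat U=(\sigma^i\hat u)_{|i|\le N}$, so that $|\hat U-q^U|<\delta$ on $[0,1]$. Take $\delta'$ so small that for every such $\hat u$ the map
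\[
\Phi(z,x)=\Psi(z,\hat U(z),x)
\]
is holomorphic at $(0,q^x(0))$, has invertible $x$-derivative there, and satisfies $|\Phi(0,q^x(0))-q^x(1)|<\delta/2$.

Evaluation of $\hat u$ at finitely many distinct points is a surjective continuous linear map, and hence is open. So Lemma~\ref{lem:Baire} applies to the family $(\sigma^i\hat u_j)_{i\in\Zb,\,j\le m}$. Openness also shows that any given non-trivial polynomial relation over $k$ among the values of $\hat u$ on $Z$ holds only on a closed nowhere dense set. By Baire's theorem, we can fix $\hat u$ such that these values are algebraically independent over $k$, the assignment $u\mapsto\hat u$ defines a difference field embedding $F\to\Pc$ over $K$, and every $K$-regular point is regular for its image. We identify $F$ with this image.

\emph{Step 4: choosing $x$.} Apply Lemma~\ref{lem:glue} to $\Phi$, with tolerance $\delta/2$ and the path
\[
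\gamma(t)=q^x(t)+t\bigl(\Phi(0,q^x(0))-q^x(1)\bigr).
\]
We obtain $h$, $B$ and $f$. Put $J=(-h,1+h)$. Let $\Xc$ be the set of $1$-periodic entire maps $p:\Cb\to\Cb^r$ with $p(\Rb)\subseteq B$. For $p\in\Xc$ and $t\in J$, put $x^p(t)=f(t,p(t))$. Then $|x^p-q^x|<\delta$ on $[0,1]$, and periodicity gives
\begin{equation}\label{eq:x}
x^p(t+1)=\Phi(t,x^p(t))\qquad(|t|<h).
\end{equation}
If $t_1,\dots,t_n\in J$ are distinct modulo $\Zb$, then $p\mapsto(p(t_1),\dots,p(t_n))$ is open, by interpolation with polynomials in $e^{2\pi iz}$. By Lemma~\ref{lem:glue}(3), so is $p\mapsto(x^p(t_1),\dots,x^p(t_n))$. As in Step~3, we can therefore fix $p$ such that $x^p$ is algebraically independent over $F|_J$, every $K$-regular point of $J$ is regular for $F|_J(x^p)$, and the values of $x^p$ on $Z\cap[0,1)$ are algebraically independent over $k(\hat u(Z))$.

\emph{Step 5: assembling the embedding.} Apply the conclusion of Lemma~\ref{lem:branch} to $g=(\hat U,x^p)$, and let $\vartheta$ be the resulting root. Restriction on $F$, together with $x\mapsto x^p$ and $\theta\mapsto\vartheta$, defines a field embedding $\psi:E_1\to\Pc(J)$. By Lemma~\ref{lem:regular}, the points $0$ and $1$ are regular for its image. So $\psi$ is $\eps$-close.

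Equation \eqref{eq:match} holds on $F$. By (a) and \eqref{eq:x} it holds for $x$ near $0$, and hence on all of $(-h,h)$. Thus it holds on $F(x)$, and $\rho_1\psi(M)=\rho_0\psi(M^\sigma)$. Both $\rho_1\psi(\beta)$ and $\rho_0\psi(\sigma\beta)$ are roots of this polynomial. By (b), their values at $0$ are the same simple root of $\psi(M^\sigma)_0$, so they are equal. This proves \eqref{eq:match} on $E_0$.

Lemma~\ref{lem:extend} now gives $\varphi:L\to\Pc$. It is the identity on $F$, because restriction to $J$ is injective. Property (2) holds by construction. Since $L/F(x)$ is algebraic, Lemma~\ref{lem:regular} shows that every $K$-regular point of $J$ is $\varphi(L)$-regular. Invariance under $\Zb$ gives (1).
\end{proof}

\begin{thm}\label{thm:closed}
$(\Pc,\sigma)$ is a difference closed field.
\end{thm}
\begin{proof}
Suppose that a finite system of equations and inequations over $\Pc$ has a solution $a$ in an extension, which we may take to be inversive. Let $K$ be the algebraic closure in $\Pc$ of the field generated by all integer shifts of the coefficients. Proposition~\ref{prop:main} embeds $K\langle a\rangle$ in $\Pc$ over $K$, and the image of $a$ is a solution.
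\end{proof}

\section{Analytic solutions of difference equations}
\label{sec:analytic}

We now return from $\Rb+i0$ to actual lines. A countable field has only countably many singularities to avoid, so most lines will serve. For a horizontal line $\ell\subseteq\Cb$, let $\Oc(\ell)$ be the difference ring of germs of holomorphic functions along $\ell$. Translation identifies it with $\Oc(\Rb)$.

\subsection{Seidenberg's theorem for the shift}

\begin{thm}\label{thm:Seidenberg}\leavevmode
\begin{enumerate}
\item Let $K$ be a countable inversive difference field of functions meromorphic on a horizontal strip. Let $\ell$ be a horizontal line in the strip that contains no pole of an element of $K$; this excludes only countably many lines. Then every finitely generated difference field extension $L$ of $K$ in which $K$ is relatively algebraically closed embeds in $\Oc(\ell)$ over $K$.
\item A finitely generated difference field $L$ of characteristic $0$ embeds in $\Oc(\Rb)$ if and only if $\sigma$ fixes every element of $L$ that is algebraic over $\Qb$.
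\end{enumerate}
\end{thm}
\begin{proof}
(1) We may assume that $\ell=\Rb$. Let $\overline K$ be the algebraic closure of $K$ in $\Pc$. It is countable and inversive, and every real point is $\overline K$-regular by Lemma~\ref{lem:regular}. Since $K$ is inversive, it is still relatively algebraically closed in the inversive closure $L^*$ of $L$. So $L^*\otimes_K\overline K$ is a field, and under $\sigma\otimes\sigma$ it has the form $\overline K\langle a\rangle$. Proposition~\ref{prop:main}(1) embeds it in $\Oc(\Rb)$.

(2) An analytic function that is algebraic over $\Qb$ is constant, so the condition is necessary. For sufficiency, apply (1) to the field $K$ of algebraic numbers in $L$, regarded as constant functions.
\end{proof}

\begin{cor}\label{cor:single}
Let $G(y_0,\dots,y_n)$ be a polynomial of positive degree whose coefficients are meromorphic on a horizontal strip. For all but countably many horizontal lines $\ell$ in the strip, the equation
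\[
G(f(z),f(z+1),\dots,f(z+n))=0
\]
has a solution $f$ that is holomorphic along the whole of $\ell$.
\end{cor}
\begin{proof}
Let $K$ be generated by the integer shifts of the coefficients, and take $\ell$ and $\overline K$ as above. By Cohn's abstract existence theorem \cite{Cohn48}, an irreducible difference polynomial of positive degree has a zero in some difference field extension. Apply this over $\overline K$ to an irreducible factor of $G$, and then use Proposition~\ref{prop:main}(1).
\end{proof}

The corollary also covers $q$-difference equations and Mahler equations with rational coefficients, after substituting $q^z$ or $\exp(d^z)$ for the independent variable.

\subsection{Generic points of difference varieties}

Write $\Cb(z)\{y\}$ for the ring of difference polynomials in $y=(y_1,\dots,y_n)$. Irreducible difference varieties correspond to \emph{reflexive prime} ideals, that is, prime ideals $\pfr$ with $\sigma^{-1}(\pfr)=\pfr$. A tuple $f$ is a \emph{generic zero} of $\pfr$ if the difference polynomials vanishing at $f$ are exactly the elements of $\pfr$.

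Over $\Cb(z)$ we need no hypothesis on algebraic elements. The reason is the following special case of Babbitt's compatibility theorem.

\begin{fact}[{\cite{Babbitt}, \cite[Thm.~5.4.22]{Levin}}]\label{fact:Babbitt}
Suppose that an inversive difference field $K_0$ of characteristic $0$ has no proper difference field extension of finite degree. Then any two difference field extensions of $K_0$ embed over $K_0$ in a common one.
\end{fact}

This applies to $k(z)$, for any algebraically closed $k\subseteq\Cb$. Indeed, the finite branch points of a finite difference extension form a finite set invariant under $z\mapsto z+1$. So there are none, and the extension is trivial because the affine line is simply connected.

\begin{thm}\label{thm:generic}
Let $\pfr$ be a reflexive prime ideal of $\Cb(z)\{y\}$.
\begin{enumerate}
\item For all but countably many horizontal lines $\ell$, the ideal $\pfr$ has a generic zero in $\Oc(\ell)^n$.
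\item The ideal $\pfr$ has a generic zero in $\Pc^n$ that is analytic on a half-line $[t_0,\infty)$.
\end{enumerate}
\end{thm}
\begin{proof}
The ideal $\pfr$ is countably generated. So there is a countable algebraically closed $k\subseteq\Cb$ such that $\pfr$ is generated by $\pfr_0=\pfr\cap k(z)\{y\}$. For (1), let $\ell=\Rb+i\lambda$ be any horizontal line disjoint from $k$. For (2), put $\lambda=0$. Embed $\Cb(z)$ in $\Pc$ by $z\mapsto z+i\lambda$, and let $K$ be the algebraic closure of the image of $k(z)$.

By Fact~\ref{fact:Babbitt}, there is an extension $L=K\langle a\rangle$ in which $a$ is a generic zero of $\pfr_0$ over $k(z)$. Choose coordinates $(u,x)$ and a $K$-regular point $t_0$. Let $\varphi$ be given by Proposition~\ref{prop:main}, with this $k$ and with $Z=k\cap\Rb$.

We claim that $z$ and the functions $\varphi(\sigma^iu_j)$ and $\varphi(x_l)$ are algebraically independent over $\Cb$. Otherwise $G(z,\varphi(w))=0$ for a non-zero complex polynomial $G$ and a tuple $w$ of $\nu\ge1$ distinct elements among the $\sigma^iu_j$ and $x_l$. Let $k'$ be generated over $k$ by the coefficients of $G$, and let $d$ be the transcendence degree of $k'/k$. Choose $d+1$ rational points $\zeta\in[t_0,t_0+1)$ with $G(\zeta,\cdot)\ne0$. Each tuple $\varphi(w)(\zeta)$ has transcendence degree at most $\nu-1$ over $k'$. So the transcendence degree of all these tuples over $k$ is at most
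\[
d+(d+1)(\nu-1)<(d+1)\nu.
\]
The points $\zeta$ are distinct modulo $\Zb$, so this contradicts Proposition~\ref{prop:main}(2).

By the claim, $\varphi(L)$ and $\Cb$ are algebraically disjoint over $k$. They are then linearly disjoint, because $k$ is algebraically closed. Hence $\varphi(L)$ and $\Cb(z)$ are linearly disjoint over $k(z)$. It follows that the ideal of $\varphi(a)$ over $\Cb(z)$ is generated by $\pfr_0$, and so equals $\pfr$.

In case (1), every real point is $K$-regular, so $\varphi(a)\in\Oc(\Rb)^n$. Translating back to $\ell$ finishes the proof. In case (2), Proposition~\ref{prop:half-line} shows that $\varphi(a)$ is analytic on $[t_0,\infty)$ if $t_0$ was chosen large enough.
\end{proof}

Part (2) is set on the real axis, as Cohn's theorem is. The generic zero has no jumps anywhere, and it has no singularities at all from some point on. We also obtain the difference analogue of Ritt's analytic theorem of zeros. Recall that the perfect ideal generated by a set $\Sigma$ is the intersection of the reflexive prime ideals that contain $\Sigma$ \cite{RittRaudenbush,Cohn65}.

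\begin{cor}
Let $\Sigma\subseteq\Cb(z)\{y\}$ and $G\in\Cb(z)\{y\}$. Then $G$ vanishes on every solution of $\Sigma$ that is analytic on a right half-line if and only if $G$ lies in the perfect ideal generated by $\Sigma$.
\end{cor}
\begin{proof}
Germs at $+\infty$ of analytic functions form a domain on which $\sigma$ is injective. So the ideal of any such solution is a reflexive prime ideal containing $\Sigma$. By Theorem~\ref{thm:generic}(2), every reflexive prime ideal containing $\Sigma$ arises in this way.
\end{proof}

\subsection{Decidability, Frobenius, and a pseudofinite field}

We use two known results. The theory $\ACFA$ is recursively axiomatized, and its completions are determined by the characteristic and the action of $\sigma$ on the algebraic closure of the prime field \cite[(1.4)]{CH}. Each of its axioms holds in $(\overline{\Fb}_p,x\mapsto x^p)$ for all large primes $p$ \cite{Hrushovski}.

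\begin{cor}\label{cor:decidable}\leavevmode
\begin{enumerate}
\item The first-order theory of $(\Pc,\sigma)$ is decidable.
\item It is decidable whether a finite system of difference equations and inequations over $\Qb$ has a solution in analytic functions $\Rb\to\Cb$. The answer is the same whether $\ne0$ means ``not identically zero'' or ``nowhere zero''.
\item A sentence holds in $(\Pc,\sigma)$ if and only if there is a number field $N$ such that it holds in $(\overline{\Fb}_p,x\mapsto x^p)$ for all but finitely many primes $p$ that split completely in $N$.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem~\ref{thm:closed}, the theory of $\Pc$ is axiomatized by $\ACFA$, characteristic $0$, and the statements that $\sigma$ fixes the roots of each monic integer polynomial. This gives (1). By Theorem~\ref{thm:Seidenberg}(2), the difference field generated by a solution in $\Pc$ embeds in $\Oc(\Rb)$, where its non-zero elements become units. This gives (2).

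A sentence true in $\Pc$ follows from finitely many of the axioms. Let $N$ split the finitely many polynomials that they mention. This gives one direction of (3). The other follows by applying the first to the negation, since infinitely many primes split completely in any two given number fields.
\end{proof}

By contrast, solvability of systems of difference equations and inequations in complex sequences is undecidable \cite{PSW}.

The fixed field of a model of $\ACFA$ is pseudofinite \cite{CH}, so the periodic Puiseux functions form a pseudofinite field. Lemma~\ref{lem:branch} gives a smaller and more familiar example.

\begin{thm}\label{thm:psf}
Let $\Fc$ be the field of Laurent series $\sum_{n\in\Zb}c_nT^n$ that converge on some annulus $1-\eps<|T|<1$ and are algebraic over $\Cb(T)$. Then $\Fc$ is pseudofinite.
\end{thm}
\begin{proof}
Put $T=e^{2\pi iz}$, and let $A$ be the algebraic closure of $\Cb(T)$ in $\Pc$. Then $\Fc$ is the fixed field of $\sigma$ on $A$. So its absolute Galois group is topologically generated by $\sigma$. The group is $\widehat{\Zb}$, since the orbit of $e^{2\pi iz/n}$ has length $n$.

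By Ax's theorem \cite{Ax}, it remains to show that $\Fc$ is pseudo-algebraically closed. By \cite[Thm.~11.2.3]{FJ}, it suffices to find a zero in $\Fc^2$ of each absolutely irreducible $H\in\Fc[w,Y]$ in two variables. After a linear change of variables and scaling, $H$ is monic in $Y$. Let $K\subseteq\Pc$ be the algebraic closure of the field generated by its coefficients. After a real translation, $0$ and $1$ are $K$-regular.

Since $H_0=H_1$, we can apply Lemma~\ref{lem:branch} with $(q_0,\theta_0)=(q_1,\theta_1)$. The path $q$ is a loop, so it is uniformly approximated by Laurent polynomials $g$ in $T$. The lemma gives a root $\vartheta\in A$ of $H(g,Y)$, and $\sigma\vartheta$ is also a root. For a good enough approximation, $\vartheta(0)$ and $\sigma\vartheta(0)$ are both the unique root of $H_0(g(0),Y)$ near $\theta_0$, and this root is simple. Hence $\sigma\vartheta=\vartheta$, and $(g,\vartheta)\in\Fc^2$.
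\end{proof}

\section{Limitations and questions}
\label{sec:questions}

Our solutions are holomorphic on a neighborhood of a line, and that neighborhood may become arbitrarily thin at infinity. This cannot be avoided, even for one first-order equation with constant coefficients. A related obstruction for differential-difference systems appears in \cite{LOPS}.

\begin{prop}
The equation $f(z)^4f(z+1)^2=f(z)^4-2$ has a non-constant solution in $\Oc(\Rb)$. It has no non-constant meromorphic solution on any connected open set $\Omega$ with $\Omega+1\subseteq\Omega$.
\end{prop}
\begin{proof}
Let $X$ be transcendental over $\overline\Qb$, and let $Y^2=1-2/X^4$. Some automorphism of the algebraic closure of $\overline\Qb(X)$ fixes $\overline\Qb$ and sends $X$ to $Y$. Theorem~\ref{thm:Seidenberg}(2) then gives a solution in $\Oc(\Rb)$ that is transcendental over $\Qb$. It is non-constant, since constant solutions are algebraic.

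Suppose that $f$ is a non-constant solution on $\Omega$. Then $g=f^2$ satisfies $g(z+n)=R^n(g(z))$, where $R^n$ is the $n$th iterate of $R(x)=1-2/x^2$. The critical points of $R$ are $0$ and $\infty$, and
\[
0\mapsto\infty\mapsto1\mapsto-1\mapsto-1.
\]
Both are strictly preperiodic, so the Julia set is the whole sphere and the iterated preimages of $0$ are dense \cite[\S\S4, 14, 16]{Milnor}. Take a disc in $\Omega$ on which $g$ is holomorphic and injective. It contains a point $z_0$ with $R^n(g(z_0))=0$ for some $n$. Since $0$ is not a critical value of $R^n$, the function $f^2$ has a simple zero at $z_0+n$. This is impossible.
\end{proof}

Seidenberg's theorem also holds for countably generated differential fields. Its difference analogue does not.

\begin{prop}
There is a countable difference field, with all its algebraic numbers fixed, that does not embed in $\Pc$.
\end{prop}
\begin{proof}
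A non-zero periodic $s\in\Pc$ is holomorphic without zeros on a strip $0<\im z<\eta$. There $\log s(z+1)=\log s(z)+2\pi im$ for some $m\in\Zb$. So $\sigma$ multiplies every $n$th root of $s$ by $e^{2\pi im/n}$. If $\sigma$ fixes a $2^j$th root of $s$ for every $j$, then $m=0$, and $\sigma$ fixes the cube roots too. Now take $\overline\Qb(s^{1/3},s^{1/2},s^{1/4},\dots)$ with $s$ transcendental, and let $\sigma$ move $s^{1/3}$ while fixing $\overline\Qb$ and every $s^{1/2^j}$.
\end{proof}

Three questions remain open. The first concerns the theory $\mathsf{DCFA}$ of existentially closed difference-differential fields \cite{Bustamante}. The derivation $d/dz$ does not make $\Pc$ a model, since $\sigma$ fixes all of its constants. A second variable would remove this obstruction.

\begin{quest}
Can one obtain a model of $\mathsf{DCFA}$ from functions $f(z,t)$, with the shift in $z$ and the derivative in $t$, by taking germs along $\Rb+i0$ in $z$ and at a generic point in $t$ as in \cite{Hanson}?
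\end{quest}

The equation $y^2=z$ shows that Theorem~\ref{thm:generic}(1) must exclude some lines.

\begin{quest}
Is it decidable whether a system of difference equations over $\Qb(z)$ has a solution that is meromorphic along the real axis itself?
\end{quest}

\begin{quest}
Do the other completions of $\ACFA$, in particular those of positive characteristic, have equally explicit models?
\end{quest}

\appendix

\section{Generic zeros are analytic on a half-line}
\label{ap:half-line}

We finish the proof of Theorem~\ref{thm:generic}(2). Let $k\subseteq\Cb$ be countable and algebraically closed, let $K$ be the algebraic closure of $k(z)$ in $\Pc$, and put $Z=k\cap\Rb$. By Lemma~\ref{lem:regular}, every point of $\Rb\setminus Z$ is $K$-regular.

\begin{prop}\label{prop:half-line}
Let $L=K\langle a\rangle$ have coordinates $(u,x)$. If $t_0\in\Rb\setminus Z$ is large enough, then for every embedding $\varphi$ as in Proposition~\ref{prop:main}, the tuple $\varphi(a)$ is analytic on $[t_0,\infty)$.
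\end{prop}
\begin{proof}
Let $\mathbf u=(\sigma^iu)_{i\in\Zb}$. Each non-zero $c\in L$ is a root of an irreducible polynomial over the polynomial ring $k[z,\mathbf u,x]$. Let $D_c\ne0$ be the product of its leading coefficient, its constant coefficient and its discriminant. Let $S_c$ be the finite set of $\zeta\in k$ for which $D_c$ becomes the zero polynomial when $z=\zeta$.

Each $x_l$ satisfies a non-trivial polynomial equation over $k[z,\mathbf u,\sigma x]$. Let $e_l\ne0$ be its leading coefficient. Let $S$ be the union of the sets $S_c$, as $c$ ranges over the $e_l$ and the non-zero entries of $a$ and $\sigma x$. This finite set does not depend on $t_0$ or $\varphi$. Take $t_0$ larger than all of its real elements.

Call $\zeta\in Z$ \emph{good} if $\varphi(x)$ is analytic at $\zeta$ and the entries of $\varphi(\mathbf u,x)(\zeta)$ are algebraically independent over $k$. If $\zeta$ is good and $\zeta\notin S_c$, then $\varphi(D_c)(\zeta)\ne0$. So $\varphi(c)$ is analytic and non-zero at $\zeta$.

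By Proposition~\ref{prop:main}(2), every point of $Z\cap[t_0,t_0+1)$ is good. Suppose that $\zeta\ge t_0$ is good. Then $\varphi(\sigma x)$ is analytic at $\zeta$, so $\varphi(x)$ is analytic at $\zeta+1$. Put
\[
k_\zeta=k(\varphi(\mathbf u)(\zeta))=k(\varphi(\mathbf u)(\zeta+1)).
\]
Since $\varphi(e_l)(\zeta)\ne0$ for every $l$, the $r$ numbers $\varphi(x)(\zeta)$ are algebraic over $k_\zeta(\varphi(x)(\zeta+1))$. They are algebraically independent over $k_\zeta$, so the $r$ numbers $\varphi(x)(\zeta+1)$ are too. Thus $\zeta+1$ is good.

By induction, every point of $Z\cap[t_0,\infty)$ is good, and $\varphi(a)$ is analytic at each of them. At the points outside $Z$ it is analytic by Proposition~\ref{prop:main}(1).
\end{proof}

\end{document}
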